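\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dg}{\mathbf d}
\newcommand{\gm}{\operatorname{gm}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Exact Asymptotics and Valid Tests for Multivariate Stochastic Dominance via Matching and Randomization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Samples from two multivariate distributions often violate first-order stochastic dominance even when the distributions themselves are ordered. The size of the violation is the number of observations that a best monotone matching leaves unmatched, and it equals the Kolmogorov--Smirnov statistic over all upper sets. With two or more attributes, classical limit theory does not apply to this statistic. Its order of magnitude was found in the 1980s, but not its asymptotic value. We determine this value in every dimension $d\ge2$, for a broad class of densities and under local alternatives. After division by $\sqrt n(\log n)^{3/4}$ when $d=2$ and by $n^{1-1/d}$ when $d\ge3$, the statistic converges to the value of a variational problem over monotone surfaces that involves a single universal constant. In particular, the limit exists in Shor's up-right matching theorem. When the optimal surface is well separated, the fluctuations are Gaussian. We then show that a randomization test controls size over the entire dominance hypothesis, with a finite-sample error bound that involves neither the dimension nor the distributions, and we derive its local power.
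\end{abstract}

\section{Introduction}

Multivariate first-order stochastic dominance (FOSD) ranks one alternative above another when all decision makers who prefer more of each attribute agree on the ranking. In applications the alternatives are seen through samples, and the samples often fail to be ordered. \citet{Light2026} gives an example from e-commerce data in which a group of sellers selected for its better past performance narrowly fails to dominate. He develops two relaxations that measure such failures. To interpret any such measurement, an analyst needs to know how large a failure sampling alone would produce, and whether the observed failure is larger.

For one attribute, Smirnov's theorem answers both questions. With $n$ observations from each of two identical continuous distributions, the violation is of order $\sqrt n$, and its limit law is the maximum of a Brownian bridge. For several attributes, the statistic that corresponds to Strassen's theorem is the number of observations from the first sample that cannot be matched to distinct larger observations from the second. Equivalently, it is the largest excess of the first sample over the second on an upper set. There are too many upper sets for a functional central limit theorem to hold \citep{Dudley1982}. For uniform samples, the statistic is of order $n^{1-1/d}$ when $d\ge3$ \citep{KLM1984} and of order $\sqrt n(\log n)^{3/4}$ when $d=2$ \citep{Shor1986,LeightonShor1989}. To our knowledge, the normalized statistic was not known to converge in any dimension $d\ge2$. This paper supplies the missing limit theory and a test based on it.

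Our main result, Theorem~\ref{Thm:Main}, shows that the normalized violation has a deterministic limit. An upper set can collect spurious violations by bending its boundary around the observations. The amount it collects is a surface integral of the density and of the geometric mean of the coordinates of the normal vector. This integral takes the place of the Brownian bridge. Under a local alternative, the limit is the largest sum of the surface integral and the true excess probability of the set. The formula is explicit for independent attributes and for equicorrelated normal attributes. Theorem~\ref{Thm:CLT} adds that the fluctuations around the mean are Gaussian when the best surface is well separated from its competitors.

The bivariate case is the hardest, because all length scales contribute to the violation. We use the fact that FOSD is unchanged when one attribute is multiplied and the other is divided by the same number. This symmetry reduces the combined effect of all small scales to one number, and we solve a recursion for that number. Theorem~\ref{Thm:Planar} expresses the resulting constant through a Gaussian optimization problem with a quadratic penalty.

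The universal constants are not available in closed form, so a usable test should not require them. We calibrate the statistic by randomly swapping observations between the samples. This is exact when the two distributions coincide. The dominance hypothesis also contains unequal distributions, and the usual justification of randomization in that case relies on the functional central limit theorem that fails here. Theorem~\ref{Thm:Test} gives a finite-sample guarantee that needs no such theorem and no assumption on the distributions. It applies to every bounded class of increasing utilities, and hence also to the transport statistic of \citet{Light2026}. Together with the limit theorems, it gives a test with asymptotically exact size and identifies the local alternatives that the test detects.

\subsection{Related Literature}

Our results draw on three lines of work.

\medskip\noindent\textbf{Stochastic dominance and optimal transport}. The violation we study is the transport cost used by \citet{KamihigashiStachurski2020} to define partial stochastic dominance. \citet{Light2026} and \citet{MullerWiesel2026} characterize almost stochastic dominance by transport problems with Lipschitz costs. The confidence bounds in \citet{Light2026} certify relaxed dominance. They use the fact that the empirical cost is biased upward, and they do not quantify the bias. We compute the corresponding bias for the Strassen cost and study the complementary problem of rejecting dominance.

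\medskip\noindent\textbf{Random matching}. For $d=2$ and uniform samples, our statistic is the cost of up-right matching, which arises in the analysis of bin packing \citep{KLM1984,Shor1986,RheeTalagrand1988,LeightonShor1989}. The closest recent work concerns curves in a white-noise potential. Building on the multiscale constructions of \citet{LeightonShor1989} and \citet{DingWirth2023}, \citet{OttoPalmieriWagner2025} replace length by a quadratic energy and prove that the resulting problem has a leading-order constant; see also \citet{OttoPalmieri2026}. \citet{ChengOttoPalmieri2026} and \citet{ChengOttoPalmieriWachtel2026} connect the quadratic problem, at leading order, to a random isoperimetric problem and to min--max matching. The idea of reducing a planar problem to the quadratic one is theirs. Those problems penalize the length of a curve, whereas ours constrains its direction, and we give a self-contained reduction. \citet{Armegioiu2026} obtain exact planar constants for matching with finite power costs on the torus. For $d=2$, our surface integral is the functional that \citet{DeuschelZeitouni1995} found for longest monotone subsequences. For $d\ge3$, our local argument follows the usual subadditive approach to surface tensions.

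\medskip\noindent\textbf{Statistical inference for stochastic dominance}. The tests of \citet{McFadden1989}, \citet{BarrettDonald2003} and \citet{Linton2005}, and the randomization theory of \citet{Romano1989}, use classes of test functions for which the empirical process converges. For vector outcomes, \citet{DavidovPeddada2013} restrict attention to linear scores and \citet{Rioux2024} regularize the transport problem. \citet{Arnold2026} develop sequential tests for dominance based on betting. We work with the unregularized statistic over all upper sets. Our central limit theorem uses the variance linearization of \citet{delBarrioLoubes2019}.

\section{The Empirical Violation of Dominance}
\label{Sec:Violation}

\subsection{Definition and Interpretation}

Fix $d\ge2$ and order $\R^d$ coordinatewise. A Borel set $A$ is an upper set if $x\in A$ and $x\le y$ imply $y\in A$. We write $P\preceq Q$ if $P(A)\le Q(A)$ for all upper sets. By \citet{Strassen1965}, this holds if and only if there are $X\sim P$ and $Y\sim Q$ with $X\le Y$ almost surely. Let $X_1,\ldots,X_n\sim P$ and $Y_1,\ldots,Y_n\sim Q$ be independent.

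\begin{definition}[Empirical violation]
The empirical violation of dominance is
\begin{equation}\label{Eq:Violation}
V_n:=\max_{A}\sum_{i=1}^n\{\one_A(X_i)-\one_A(Y_i)\}
=\min_{\pi}\#\{i:X_i\not\le Y_{\pi(i)}\},
\end{equation}
where $A$ ranges over upper sets and $\pi$ over permutations.
\end{definition}

The equality is Hall's theorem, so one bipartite matching computes $V_n$. Empirical FOSD holds exactly when $V_n=0$, which is also when the coordinate-score order of \citet{Light2026} holds at zero tolerance. If $P\preceq Q$, Strassen's coupling shows that $V_n$ is stochastically smaller than it would be with $Q=P$. Thus $Q=P$ is the least favorable case.

\subsection{Variational Characterization of the Limit}

We call a probability density $p$ \emph{regular} if it is continuous on a product $D$ of closed nondegenerate intervals, vanishes outside $D$, and satisfies
\[
\sum_{m\in\mathbb Z^d}\Bigl(\sup_{m+[0,1]^d}p\Bigr)^{1-1/d}<\infty .
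\]
The intervals may be unbounded. Continuous densities on a compact box and nondegenerate normal densities are regular. Set
\[
a_n:=\sqrt n(\log n)^{3/4}\quad\text{if }d=2,
\qquad
a_n:=n^{1-1/d}\quad\text{if }d\ge3 .
\]

The boundary of an upper set is a Lipschitz graph. To see this, let $\dg:=(1,\ldots,1)/\sqrt d$ and $H:=\dg^\perp$, and write $x=w+z\dg$ as $(w,z)\in H\times\R$. Then $(w,z)\le(w',z')$ if and only if $z'-z\ge\rho(w-w')$, where $\rho(w):=\sqrt d\max_iw_i$ is comparable to $|w|$ on $H$. Call $h:H\to\R$ a \emph{profile} if $h(w')-h(w)\le\rho(w-w')$ for all $w,w'$. For a profile $h$, both $\{z>h(w)\}$ and $\{z\ge h(w)\}$ are upper sets. Every upper set other than $\varnothing$ and $\R^d$ lies between these two sets for a unique $h$.

For $\nu\in\R_+^d$ let $\gm(\nu):=(\nu_1\cdots\nu_d)^{1/d}$. With $\nu$ the inner unit normal of $A$, define
\begin{equation}\label{Eq:J}
J_p(A):=\int_{\partial A}p^{1-1/d}\gm(\nu)\,d\mathcal H^{d-1}
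=\int_Hp(w,h(w))^{1-1/d}\gm\bigl(\dg-\nabla h(w)\bigr)\,dw .
\end{equation}
We also write $J_p(h)$, and we set $J_p^\star:=\sup_AJ_p(A)$. For regular $p$ we have $0<J_p^\star<\infty$, because $\partial A$ has bounded area in each unit cube.

\begin{theorem}[Exact asymptotics]\label{Thm:Main}
For each $d\ge2$ there is a constant $\kappa_d\in(0,\infty)$ with the following property. Let $P$ have a regular density $p$. Let $Q=Q_n$ have densities $q_n$ such that $(n/a_n)(p-q_n)\to f$ in $L^1(\R^d)$. Then
\begin{equation}\label{Eq:Main}
\frac{V_n}{a_n}\longrightarrow
M_p(f):=\sup_A\Bigl\{\kappa_dJ_p(A)+\int_Af\Bigr\}
\qquad\text{in }L^1 .
\end{equation}
In particular, if $Q=P$, then $V_n/a_n\to\kappa_dJ_p^\star$.
\end{theorem}

The second term in \eqref{Eq:Main} is the true violation on $A$, and the first is the violation that can be collected from noise near $\partial A$. The first term vanishes when the boundary is parallel to the coordinate axes. Statistics based on orthants therefore do not see it.

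\subsection{The Bivariate Constant}

We next identify $\kappa_2$. For an integer $N\ge3$, set $R_N:=(\log N)^{2/3}$. Let $\mathcal G_N$ be the finite set of continuous functions on $[0,N]$ that vanish at both ends, are affine between integers, take values in $N^{-1}\mathbb Z$ at integers, and have slopes at most $R_N$ in absolute value. For a function $g$ on an interval $I$, let
\[
\chi_g(w,z):=\one_I(w)\bigl(\one\{z>g(w)\}-\one\{z>0\}\bigr).
\]
With $W$ standard white noise on the plane, define
\[
\omega_N:=\frac1N\,\E\max_{g\in\mathcal G_N}\Bigl\{W(\chi_g)-\frac12\int_0^Ng'^2\Bigr\}.
\]
This is a discretized form of the problem studied by \citet{OttoPalmieriWagner2025}.

\begin{theorem}[The bivariate constant]\label{Thm:Planar}
The ratio $\omega_N/\log N$ converges to some $\omega_\star\in(0,\infty)$, and
\[
\kappa_2=2\,(2\omega_\star/3)^{3/4}.
\]
For uniform samples in the unit square, $\E V_n\sim\kappa_2\sqrt n(\log n)^{3/4}$.
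\end{theorem}

The following heuristic guides the proof. By symmetry, the expected gain from all scales below $\ell$ along a segment of slope $g'$ is $\lambda(\ell)\sqrt{1-g'^2}$ per unit of $w$. Bending a curve at a larger scale thus costs about $\lambda g'^2/2$. Balancing this cost against the noise gives $d\lambda/d\log\ell=\omega_\star\lambda^{-1/3}$, whose solution grows like $(\frac43\omega_\star\log\ell)^{3/4}$. Appendix~\ref{App:Planar} proves an upper and a lower version of this recursion.

\subsection{Fluctuations}

We say that $A^\star$ is a \emph{well-separated maximizer} if $\sup\{J_p(A):P(A\triangle A^\star)\ge\varepsilon\}<J_p(A^\star)=J_p^\star$ for every $\varepsilon>0$.

\begin{theorem}[Gaussian fluctuations]\label{Thm:CLT}
Suppose that $Q=P$ has a regular density with a well-separated maximizer $A^\star$. Then $(V_n-\E V_n)/\sqrt n$ converges in distribution to $\mathcal N\bigl(0,\,2P(A^\star)\{1-P(A^\star)\}\bigr)$.
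\end{theorem}

\begin{example}[Equicorrelated attributes]\label{Ex:Normal}
Let $P$ be normal with standard marginals and common correlation $r\in(-1/(d-1),1)$. Appendix~\ref{App:CLT} shows that the half-space $\{\sum_ix_i\ge0\}$ is a well-separated maximizer and that
\begin{equation}\label{Eq:Normal}
J_p^\star=\frac1{\sqrt d}\Bigl(\frac d{d-1}\Bigr)^{(d-1)/2}
\Bigl(\frac{1-r}{1+(d-1)r}\Bigr)^{(d-1)/(2d)} .
\end{equation}
For $d=2$ this is $\{(1-r)/(1+r)\}^{1/4}$. Thus attributes that trade off against each other produce larger spurious violations. The limiting variance in Theorem~\ref{Thm:CLT} is $1/2$ for all $r$ and $d$. Since $V_n$ depends only on coordinatewise ranks, these conclusions hold for every distribution with continuous marginals and the same copula. The case $r=0$ covers independent attributes, including the uniform distribution on the cube.
\end{example}

\section{Finite-Sample Guarantee for a Randomization Test}
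\label{Sec:Test}

We now test the hypothesis $P\preceq Q$. Let $\mathcal U$ be a nonempty countable class of increasing Borel functions, each with values in an interval of length one. For $\sigma\in\{-1,1\}^n$ define
\[
T(\sigma):=\sup_{u\in\mathcal U}\sum_{i=1}^n\sigma_i\{u(X_i)-u(Y_i)\},
\qquad T:=T(1,\ldots,1).
\]
Indicators of finite unions of orthants with rational corners give $T=V_n$. On a bounded domain, a dense subset of the zero-tolerance utilities of \citet{Light2026} gives a multiple of his minimum expected score decrease.

Let $\sigma$ be uniform and independent of the data, and let $\E_\sigma$ and $\PP_\sigma$ refer to $\sigma$ alone. Set $\overline T:=\E_\sigma T(\sigma)\ge0$, and let $c_\alpha$ be the smallest $t$ with $\PP_\sigma(T(\sigma)>t)\le\alpha$. For $K\ge1$, the test rejects dominance when
\begin{equation}\label{Eq:Test}
T>c_\alpha+K\bigl(2\overline T+\sqrt n\bigr)^{1/2}.
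\end{equation}

\begin{theorem}[Size guarantee]\label{Thm:Test}
For all $n$, $d$, $\mathcal U$, $\alpha\in(0,1)$ and $K\ge1$, and for every pair $P\preceq Q$, the probability of \eqref{Eq:Test} is at most $\alpha+6K^{-2/3}+4n^{-1/2}$.
\end{theorem}

The margin in \eqref{Eq:Test} is computed from the data. For fixed $K$ it is $o_P(\sqrt n)$ whenever $\E\overline T=o(n)$, that is, under a uniform law of large numbers. It is then smaller than the fluctuations in Theorem~\ref{Thm:CLT}, so $K$ can grow at no asymptotic cost. The next result makes this precise.

\begin{corollary}[Exact size and local power]\label{Cor:Power}
Let $T=V_n$, and let $K=K_n\to\infty$ with $K_n^2a_n/n\to0$.
\begin{enumerate}
\item[(i)] The largest rejection probability over all pairs $P\preceq Q$ converges to $\alpha$. The rejection probability converges to $\alpha$ for every $P=Q$ as in Theorem~\ref{Thm:CLT}.
\item[(ii)] In the setting of Theorem~\ref{Thm:Main}, the rejection probability converges to one if $M_p(f)>M_p(0)$ and to zero if $M_p(f)<M_p(0)$.
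\end{enumerate}
\end{corollary}

Hence a local violation is detected if, on some upper set $A$, it exceeds $\kappa_d\{J_p^\star-J_p(A)\}$.

\section{Conclusions}

We determined how much multivariate FOSD fails because of sampling alone. To first order, the violation is deterministic and is given by a variational problem over monotone surfaces. We also showed that randomization calibrates the violation over the whole dominance hypothesis, although the underlying empirical process does not converge.

Several questions remain. We do not have closed forms for the constants $\kappa_d$, and for $d=2$ the Gaussian fluctuations are smaller than the mean only by a logarithmic factor. The constants in Theorem~\ref{Thm:Test} are too large to be informative at small sample sizes. Finally, our test uses Strassen's coupling, and we do not know whether it extends to almost-dominance hypotheses with positive tolerance.

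\appendix

\section{Proofs and Technical Details for the Empirical Violation}

The constants $c,C>0$ depend only on $d$ and, where a density is present, on $p$. Suprema over all upper sets below are unchanged if we restrict them to finite unions of orthants with rational corners, so they are measurable.

\subsection{Signed Poisson processes}

Let $\xi$ be the difference of two independent Poisson processes, each with intensity $\mu$. For a Borel set $S$ with $\mu(S)<\infty$, define
\[
G(S):=\max_A\xi(A\cap S),\qquad e(S):=\E G(S)\ge0 .
\]
We write $e_n$ when $\mu$ is $n$ times Lebesgue measure and $e_n^p$ when $\mu$ has density $np$. Here $n>0$ need not be an integer. Two sets are \emph{incomparable} if no point of one is comparable with a point of the other.

\begin{lemma}\label{Lem:Basic}
\begin{enumerate}
\item[(a)] $e(S)$ is nondecreasing in $S$ and in $\mu$, and countably subadditive in $S$.
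\item[(b)] If $S_1,\ldots,S_m$ are pairwise incomparable, then $G(\bigcup_iS_i)=\sum_iG(S_i)$.
\item[(c)] $e_n(x+MS)=e_{n\det M}(S)$ for every diagonal matrix $M$ with positive diagonal.
\item[(d)] For $j\le m$, let $Z_j$ be a function of the signed points in a set $S_j$ with $\mu(S_j)\le v$. Suppose that adding a point changes $Z_j$ by at most one. Then $\Var Z_j\le Cv$ and
\[
\E\max_{j\le m}|Z_j-\E Z_j|\le C\bigl(\sqrt{v\log(2m)}+\log(2m)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarging $S$ or $\mu$ adds an independent centered process, and the previous maximizer remains available. Subadditivity holds pathwise for disjoint sets. This proves (a). For (b), use the upper set generated by the points selected in the separate problems. Part (c) holds because $x+M(\cdot)$ preserves the order.

For (d), let $N$ be the number of points in $S_j$ and let $\psi(N):=\E[Z_j\mid N]$. The bounded-differences inequality gives $\E[\exp\{\theta(Z_j-\psi(N))\}\mid N]\le\exp(\theta^2N/2)$. The function $\psi$ is $1$-Lipschitz. With $N'$ an independent copy of $N$, symmetrization gives
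\[
\E\exp\{\theta(\psi(N)-\E Z_j)\}\le\E\cosh\{\theta(N-N')\}\le\exp\{4v(\cosh\theta-1)\}.
\]
By Cauchy--Schwarz, $\E\exp\{\theta(Z_j-\E Z_j)\}\le\exp(Cv\theta^2)$ for $|\theta|\le1$. Both claims follow.
\end{proof}

For $d=2$ we use the following theorem of \citet{Shor1986} and \citet{LeightonShor1989}. Among $m\ge2$ uniform points in the square with independent random signs, the expected number left unmatched by a maximum up-right matching lies between constant multiples of $\sqrt m(\log m)^{3/4}$. By Hall's theorem and Poissonization,
\begin{equation}\label{Eq:Shor}
c\,a_n\le e_n([0,1]^2)\le C\,a_n\qquad(n\ge2).
\end{equation}

\begin{lemma}[Boxes]\label{Lem:Box}
Let $B$ be an axis-parallel box and $v:=n|B|$. Then $e_n(B)\le Cv^{1-1/d}$ if $d\ge3$, and $e_n(B)\le C\sqrt v\{\log(3+v)\}^{3/4}$ if $d=2$.
\end{lemma}

\begin{proof}
Since $e_n(B)\le v$, we may assume $v\ge2$. By Lemma~\ref{Lem:Basic}(c), we may take $B=[0,1)^d$ and $n=v$. For $d=2$ use \eqref{Eq:Shor}.

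For $d\ge3$, let $A_k$ be the union of the half-open dyadic cells of side $2^{-k}$ contained in $A\cap B$. Counting monotone paths in two-dimensional slices shows that $A_k$ has at most $4^{2^{k(d-1)}}$ possible values. If a cell meets $A$, its diagonal successor lies in $A$. Hence $(A\cap B)\setminus A_k$ is contained in a set $B_k$ that is determined by $A_k$ and has at most one cell on each diagonal, so $|B_k|\le d2^{-k}$. Choose $j$ with $2^j\le v^{1/d}<2^{j+1}$. Then
\[
\xi(A\cap B)\le\xi(A_0)+\sum_{k=1}^j\xi(A_k\setminus A_{k-1})+\#\{\text{points in }B_j\}.
\]
Lemma~\ref{Lem:Basic}(d) bounds the expected maximum over $A$ by
\[
Cv2^{-j}+C\sum_{k=0}^j\bigl(\sqrt{v2^{k(d-2)}}+2^{k(d-1)}\bigr)\le Cv^{1-1/d}.\qedhere
\]
\end{proof}

\subsection{The bivariate recursion}
\label{App:Planar}

In this subsection $d=2$ and $\mu$ is half of Lebesgue measure, so $\xi$ has the covariance of $W$. We identify $H$ with $\R$, and profiles are then the $1$-Lipschitz functions. If $|z_1-z_0|<w_1-w_0$, the \emph{diamond} with tips $(w_0,z_0)$ and $(w_1,z_1)$ is
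\[
\{(w,z):|z-z_0|<w-w_0,\ |z_1-z|<w_1-w\}.
\]
Its \emph{span} is $\ell:=\{(w_1-w_0)^2-(z_1-z_0)^2\}^{1/2}$. In the original coordinates, it is an axis-parallel rectangle of area $\ell^2/2$. By Lemma~\ref{Lem:Basic}(c), its value of $e$ depends only on $\ell$, and we write this value as $\ell\lambda(\ell)$. Then
\begin{equation}\label{Eq:SquareDiamond}
e_n([0,1]^2)=2\sqrt n\,\lambda(2\sqrt n).
\end{equation}
The function $\lambda$ is bounded on bounded intervals. By \eqref{Eq:Shor}, it is of order $(\log\ell)^{3/4}$ for large $\ell$. Let $\Diamond_L$ be the diamond with tips $(0,0)$ and $(L,0)$.

For $L,\varepsilon>0$ and $s:=L/N$, let $\mathcal G(N,L,\varepsilon)$ consist of the functions $w\mapsto\varepsilon s\,g(w/s)$ with $g\in\mathcal G_N$.

\begin{lemma}[Gaussian comparison]\label{Lem:Gauss}
If $3\le N\le L^{1/4}$, $\Lambda\ge1$ and $\varepsilon=\Lambda^{-2/3}$, then
\[
\Bigl|\E\max_{g\in\mathcal G(N,L,\varepsilon)}\Bigl\{\xi(\chi_g)-\frac\Lambda2\int_0^Lg'^2\Bigr\}-L\sqrt\varepsilon\,\omega_N\Bigr|\le CL^{9/10}.
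\]
\end{lemma}

\begin{proof}
The rescaling multiplies areas by $\varepsilon s^2$ and multiplies the penalty by $\Lambda\varepsilon^2s=s\sqrt\varepsilon$. With $W$ in place of $\xi$, the expectation is therefore exactly $L\sqrt\varepsilon\,\omega_N$.

To compare $\xi$ with $W$, we use Lindeberg's method with a smooth maximum, as in \citet{Chatterjee2005}. There are $m\le\exp(CN\log N)$ functions $\chi_g$. They are bounded by one and supported in a common set of area $v\le R_NL^2$. Replace $\max_gy_g$ by $\Phi(y):=\theta^{-1}\log\sum_g\exp(\theta y_g)$, at a cost of at most $\theta^{-1}\log m$. The third derivative of $\Phi$ in a direction $y$ is at most $8\theta^2\|y\|_\infty^3$ in absolute value.

Split $\xi$ into $k$ independent processes of intensity $\mu/k$, and replace them one at a time by Gaussian processes with the same covariance. The third moment of the sup norm is at most $v/k+o(1/k)$ for each Poisson piece and is $o(1/k)$ for each Gaussian piece. As $k\to\infty$, Taylor's formula bounds the total change by $C\theta^2v$. Optimizing $\theta$ gives the error $Cv^{1/3}(\log m)^{2/3}\le CL^{9/10}$.
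\end{proof}

\begin{lemma}[Upper recursion]\label{Lem:Upper}
Let $3\le N\le L^{1/4}$ and $\Lambda\ge1$. Suppose that $2\Lambda^{2/3}\le R_N$ and that $\lambda(\ell)\le\Lambda$ for all $\ell\le3L/N$. Then
\[
\lambda(L)\le\Lambda+\Lambda^{-1/3}\omega_N+C\sqrt{\log N}.
\]
\end{lemma}

\begin{proof}
Set $\varepsilon:=\Lambda^{-2/3}$, $s:=L/N$ and $b:=\varepsilon s/N$. Write $\Diamond_L=\{|z|<\phi(w)\}$, where $\phi(w):=\min\{w,L-w\}_+$. Given an upper set $A$, the upper set $A':=(A\cap\{z>-\phi\})\cup\{z\ge\phi\}$ agrees with $A$ in $\Diamond_L$ and with $\{z\ge0\}$ elsewhere. Its profile $h$ vanishes at $0$ and $L$.

Let $g$ interpolate linearly the values $g_i:=b\lfloor h(is)/b\rfloor$ at the points $is$. The increments $\Delta_i:=g_i-g_{i-1}$ satisfy $|\Delta_i|<s+b\le2s$. Since $2\le\varepsilon R_N$, we have $g\in\mathcal G(N,L,\varepsilon)$.

Over the $i$th interval, the graphs of $h$ and $g$ both lie in the diamond with tips $((i-1)s-b,g_{i-1})$ and $(is+b,g_i)$. Let $S_i$ be the part of this diamond above that interval, and set
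\begin{equation}\label{Eq:Zi}
Z_i:=G(S_i)-\xi(S_i\cap\{z>g\}).
\end{equation}
Above the interval, $A'$ and $\{z>g\}$ agree outside $S_i$. Hence, almost surely and for all $A$,
\begin{equation}\label{Eq:UpperSplit}
\xi(A\cap\Diamond_L)\le\xi(\Diamond_L\cap\{z>0\})+\xi(\chi_g)+\sum_{i=1}^NZ_i .
\end{equation}

Regard $Z_i$ as indexed by the deterministic triple $(i,g_{i-1},g_i)$. The span $\ell_i$ of the $i$th diamond satisfies $\ell_i^2=(s+2b)^2-\Delta_i^2\le9s^2$, so
\[
\E Z_i\le\Lambda\ell_i\le\Lambda\Bigl(s+\frac{\ell_i^2-s^2}{2s}\Bigr)
\le\Lambda\Bigl(s-\frac{\Delta_i^2}{2s}+4b\Bigr).
\]
There are at most $N^C$ triples, and each $S_i$ has area at most $5s^2$. By Lemma~\ref{Lem:Basic}(d), the expected maximum of $|Z_i-\E Z_i|$ over all triples is at most $Cs\sqrt{\log N}$.

Now maximize \eqref{Eq:UpperSplit} over $A$ and take expectations. The first term has mean zero, and $\sum_i\Delta_i^2/s=\int g'^2$. Lemma~\ref{Lem:Gauss} gives
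\[
L\lambda(L)\le L\Lambda+4Nb\Lambda+L\sqrt\varepsilon\,\omega_N+CL^{9/10}+CL\sqrt{\log N}.
\]
Finally, $Nb\Lambda=L\Lambda^{1/3}/N\le L$.
\end{proof}

Until its existence as a limit is proved, let $\omega_\star:=\limsup_N\omega_N/\log N\in[0,\infty]$.

\begin{lemma}[Lower recursion]\label{Lem:Lower}
$\liminf_{\ell\to\infty}\lambda(\ell)/(\log\ell)^{3/4}\ge(4\omega_\star/3)^{3/4}$.
\end{lemma}

\begin{proof}
Fix $\beta>0$ with $\frac34\beta^{4/3}<\omega_\star$. Let $C_0$ be the absolute constant in \eqref{Eq:TubeFluct} below, and fix $N\ge4$ such that
\begin{equation}\label{Eq:ChoiceN}
\omega_N-C_0(\log N)^{5/6}>\tfrac34\beta^{4/3}\log N .
\end{equation}
Write $R:=R_N$. For $\ell\ge3$ define $\Lambda(\ell):=\beta(\log\ell)^{3/4}$, $\varepsilon(\ell):=\Lambda(\ell)^{-2/3}$, and the tube
\[
\tau(\ell):=\Diamond_\ell\cap\{|z|<R\varepsilon(\ell)\ell\}.
\]
We show that, for a sufficiently large $\ell_0$ and $B:=\Lambda(\ell_0)$,
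\begin{equation}\label{Eq:Induction}
e(\tau(\ell))\ge\ell\{\Lambda(\ell)-B\}\qquad\text{for all }\ell\ge3 .
\end{equation}
This proves the lemma, because $\tau(\ell)\subseteq\Diamond_\ell$ and $\beta$ is arbitrary. The claim is trivial for $\ell\le\ell_0$. It therefore suffices to prove it at $L>\ell_0$, assuming that it holds on $[L/(2N),L/N]$. Below, $o(1)$ refers to $L\to\infty$ with $\beta$ and $N$ fixed. It is uniform in $g$ and $i$ and does not depend on $B$.

\emph{Step 1: a family of competitors.} Put $s:=L/N$, $\Lambda:=\Lambda(L)$ and $\varepsilon:=\varepsilon(L)$, and take $g\in\mathcal G(N,L,\varepsilon)$. Its increments satisfy $|\Delta_i|\le R\varepsilon s$, so its $i$th segment has span $\ell_i=(s^2-\Delta_i^2)^{1/2}=s(1-o(1))$. A translation and a positive diagonal map of determinant one send the horizontal axis of $\Diamond_{\ell_i}$ to this segment. Let $S_i$ be the image of $\tau(\ell_i)$. It is the part of the diamond on the $i$th segment where
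\[
|z-g(w)|<R\varepsilon(\ell_i)\ell_i^2/s .
\]
For large $L$, the right-hand side is at most $2R\varepsilon s$. Thus $|S_i|\le4R\varepsilon s^2$. Since $|g|\le R\varepsilon L/2$ and $N\ge4$, we also have $S_i\subseteq\tau(L)$.

The sets $S_i$ are pairwise incomparable. Their union is $\{g^-<z<g^+\}$ for two profiles $g^-\le g^+$ that agree with $g$ at its nodes and vanish outside $[0,L]$. By Lemma~\ref{Lem:Basic}(b), one upper set $A$ attains $G(S_i)$ for all $i$. Use $(A\cap\{z>g^-\})\cup\{z\ge g^+\}$ as a competitor. With $Z_i$ defined by \eqref{Eq:Zi}, almost surely and for every $g$,
\begin{equation}\label{Eq:LowerSplit}
G(\tau(L))\ge\xi(\tau(L)\cap\{z>0\})+\xi(\chi_g)+\sum_{i=1}^NZ_i .
\end{equation}

\emph{Step 2: the means.} By Lemma~\ref{Lem:Basic}(c) and the induction hypothesis,
\[
\E Z_i\ge\ell_i\{\Lambda(\ell_i)-B\}\ge s\{\Lambda(\ell_i)-B\}-(s-\ell_i)\Lambda .
\]
We have $s-\ell_i\le\Delta_i^2/(2s)+s(R\varepsilon)^4$ and $\Lambda\varepsilon^4=o(\sqrt\varepsilon)$. Moreover, $\log\ell_i=\log L-\log N+o(1)$ and $\sqrt\varepsilon=\beta^{-1/3}(\log L)^{-1/4}$, so
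\[
\Lambda(\ell_i)=\Lambda-\bigl\{\tfrac34\beta^{4/3}\log N+o(1)\bigr\}\sqrt\varepsilon .
\]
Consequently,
\[
\sum_i\E Z_i\ge L(\Lambda-B)-\frac\Lambda2\int_0^Lg'^2-L\sqrt\varepsilon\bigl\{\tfrac34\beta^{4/3}\log N+o(1)\bigr\}.
\]

\emph{Step 3: the fluctuations.} As before, there are at most $N^C$ triples $(i,g_{i-1},g_i)$. The area bound in Step 1 and Lemma~\ref{Lem:Basic}(d) give
\begin{equation}\label{Eq:TubeFluct}
\E\max|Z_i-\E Z_i|\le C\bigl(s\sqrt{R\varepsilon\log N}+\log N\bigr)
\le s\sqrt\varepsilon\bigl\{C_0(\log N)^{5/6}+o(1)\bigr\}.
\end{equation}
Maximize \eqref{Eq:LowerSplit} over $g$, take expectations, and apply Lemma~\ref{Lem:Gauss}. We obtain
\[
\frac{e(\tau(L))}L\ge\Lambda-B+\sqrt\varepsilon\bigl\{\omega_N-C_0(\log N)^{5/6}-\tfrac34\beta^{4/3}\log N-o(1)\bigr\}.
\]
By \eqref{Eq:ChoiceN}, the expression in braces is positive once $\ell_0$ is large. This proves \eqref{Eq:Induction}.
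\end{proof}

\begin{proposition}\label{Prop:Square}
We have $\omega_N/\log N\to\omega_\star\in(0,\infty)$ and $e_n([0,1]^2)/a_n\to2(2\omega_\star/3)^{3/4}$.
\end{proposition}

\begin{proof}
Let $\beta^\star:=\limsup\lambda(\ell)/(\log\ell)^{3/4}$. By \eqref{Eq:Shor}, $0<\beta^\star<\infty$, and Lemma~\ref{Lem:Lower} gives $\omega_\star<\infty$. Fix $\delta\in(0,1/4)$ and $\beta>\beta^\star$. Take $N:=\lfloor L^\delta\rfloor$ and $\Lambda:=\beta\{(1-\delta)\log L\}^{3/4}$. The hypotheses of Lemma~\ref{Lem:Upper} hold for large $L$, because $\Lambda^{2/3}$ is of order $(\log L)^{1/2}$ and $R_N$ is of order $(\log L)^{2/3}$. Hence
\begin{equation}\label{Eq:Recursion}
\frac{\lambda(L)}{(\log L)^{3/4}}\le\beta(1-\delta)^{3/4}
+\frac{\delta}{\beta^{1/3}(1-\delta)^{1/4}}\,\frac{\omega_N}{\log N}+o(1).
\end{equation}
Take the limit superior and let $\beta\downarrow\beta^\star$. Then subtract $\beta^\star$, divide by $\delta$, and let $\delta\downarrow0$. This gives $\frac34(\beta^\star)^{4/3}\le\omega_\star$. With Lemma~\ref{Lem:Lower}, we conclude that $\lambda(\ell)/(\log\ell)^{3/4}\to\beta^\star=(4\omega_\star/3)^{3/4}$.

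Since the left side of \eqref{Eq:Recursion} converges, we can repeat the argument along values $L=N^{1/\delta}$ that attain $\liminf\omega_N/\log N$. It shows that this limit inferior is at least $\omega_\star$. The last claim follows from \eqref{Eq:SquareDiamond}.
\end{proof}

\subsection{Neighborhoods of flat and curved surfaces}

We return to general $d\ge2$. For a compact set $F$, let $F^t$ be its open $t$-neighborhood. Note that $a_{bn}/a_n\to b^{1-1/d}$ for fixed $b>0$.

\begin{lemma}[Flat pieces]\label{Lem:Flat}
There is $\kappa_d\in(0,\infty)$, with $\kappa_2=2(2\omega_\star/3)^{3/4}$, such that the following holds. Let $F$ be a compact $(d-1)$-dimensional parallelepiped with area $|F|$ and unit normal $\nu\in\R_+^d$. Then
\[
\lim_{t\downarrow0}\limsup_n\frac{e_n(F^t)}{a_n}\le\kappa_d\gm(\nu)|F|
\le\inf_{t>0}\liminf_n\frac{e_n(F^t)}{a_n}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma(r,t)$ be the product of a cube of side $r$ in $H$, of fixed orientation, with $(-t,t)$. We first find $\psi_\infty\in(0,\infty)$ such that
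\begin{equation}\label{Eq:Slab}
\psi_\infty r^{d-1}\le\liminf_n\frac{e_n(\Gamma(r,t))}{a_n}
\le\limsup_n\frac{e_n(\Gamma(r,t))}{a_n}\le\psi_\infty(r+Ct)^{d-1}.
\end{equation}
For $d=2$, the slab lies in a square with diagonal $r+2t$. It also contains finitely many incomparable open squares whose diagonals sum to $r$. By Proposition~\ref{Prop:Square}, \eqref{Eq:Slab} holds with $\psi_\infty=\sqrt2\,(2\omega_\star/3)^{3/4}$.

For $d\ge3$, set $\psi(t):=\inf_re_1(\Gamma(r,t))/r^{d-1}$. Slabs of half-height $t$ whose bases are at distance at least $Ct$ are incomparable. Packing and covering a large slab gives
\[
\Bigl\lfloor\frac L{r+Ct}\Bigr\rfloor^{d-1}e_1(\Gamma(r,t))\le e_1(\Gamma(L,t))
\le\Bigl\lceil\frac L{r'}\Bigr\rceil^{d-1}e_1(\Gamma(r',t)).
\]
Letting $L\to\infty$ and minimizing over $r'$ yields
\[
\psi(t)r^{d-1}\le e_1(\Gamma(r,t))\le\psi(t)(r+Ct)^{d-1}.
\]
Thus $\psi$ is positive. It is nondecreasing, and it is bounded by Lemma~\ref{Lem:Box} with $r=t$. Let $\psi_\infty$ be its limit. Since $e_n(\Gamma(r,t))=e_1(\Gamma(n^{1/d}r,n^{1/d}t))$, we obtain \eqref{Eq:Slab}.

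Set $\kappa_d:=\sqrt d\,\psi_\infty$, and note that $\gm(\dg)=1/\sqrt d$. For $F\subseteq H$, the upper bound follows by covering $F$ with finitely many cubes. The lower bound follows by packing disjoint compact cubes into $F$, since thin slabs over them are incomparable.

If all $\nu_i>0$, a translation and the map $M=\operatorname{diag}(\nu)$ send $F$ into $H$. The map $M$ multiplies the vector $|F|\nu$ by $(\det M)M^{-1}$, so it multiplies $\gm(\nu)|F|$ by $(\det M)^{1-1/d}$. The claim then follows from Lemma~\ref{Lem:Basic}(c).

If some $\nu_i=0$, then $F^t$ is covered by $O(t^{2-d})$ boxes with side $O(1)$ in direction $i$ and side $t$ in the other directions. Lemma~\ref{Lem:Box} gives $\limsup_ne_n(F^t)/a_n=O(t^{2-d+(d-1)^2/d})=O(t^{1/d})$.
\end{proof}

For a profile $h$, define the shell $S_t(h):=\{|z-h(w)|<t\}$.

\begin{lemma}[Shells]\label{Lem:Shell}
Let $p\ge0$ be continuous on a compact box $D$ and zero outside it. For every profile $h$,
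\[
\lim_{t\downarrow0}\limsup_n\frac{e_n^p(S_t(h))}{a_n}\le\kappa_dJ_p(h)
\le\inf_{t>0}\liminf_n\frac{e_n^p(S_t(h))}{a_n}.
\]
\end{lemma}

\begin{proof}
Let $\Omega\subset H$ be a cube whose interior contains the projection of $D$. Let $j(w)$ be the second integrand in \eqref{Eq:J}, and fix $\eta\in(0,1)$. Write $I(w,r)\subset H$ for the closed cube with center $w$ and side $r$. At a point of differentiability of $h$, let $F(w,r)$ be the graph of the tangent map over $I(w,r)$. For this piece, the product of $\gm(\nu)$ and the area is $r^{d-1}\gm(\dg-\nabla h(w))$. Almost every $w$ is both a point of differentiability and a Lebesgue point of $j$, and we consider only such points.

\emph{Upper bound.} By Lemma~\ref{Lem:Flat}, choose $\varepsilon=\varepsilon(w)$ such that
\[
\limsup_ne_n(F(w,1)^{2\varepsilon})/a_n\le\kappa_d\gm(\dg-\nabla h(w))+\eta .
\]
For all small $r$, the part of $S_{\varepsilon r}(h)$ above $I(w,r)$ lies in $F(w,r)^{2\varepsilon r}$, which is a dilate of $F(w,1)^{2\varepsilon}$. On that set $p\le p(w,h(w))+\eta$, because $p$ is upper semicontinuous. By Lemma~\ref{Lem:Basic}, for small $r$ this part contributes at most $\kappa_d\int_{I(w,r)}j+C\sqrt\eta\,r^{d-1}$ to the normalized limit superior.

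By Vitali's covering theorem, finitely many disjoint such cubes in $\Omega$ cover all of $\Omega$ except a set of measure at most $\eta$. The remainder is a finite union of boxes. For small $t$, the part of $S_t(h)$ above it is covered by $C\eta t^{1-d}$ axis-parallel cubes of side $Ct$. By Lemma~\ref{Lem:Box}, these contribute at most $C\eta$. Sum the contributions and let $\eta\downarrow0$.

\emph{Lower bound.} At almost every point where the graph of $h$ meets $\partial D$, its normal is a coordinate vector. Such points do not contribute to $J_p(h)$. Fatou's lemma therefore gives $\liminf_{\theta\downarrow0}J_p((1-\theta)h)\ge J_p(h)$. Also, $(1-\theta)h\to h$ uniformly on $\Omega$. We may thus assume that, for some $\theta>0$,
\begin{equation}\label{Eq:Strict}
h(w')-h(w)\le(1-\theta)\rho(w-w')\qquad\text{for all }w,w'.
\end{equation}

Fix $t,\varepsilon>0$. Consider $w$ with $j(w)>0$ and $(w,h(w))$ in the interior of $D$. For all small $r$, the following hold:
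\begin{itemize}
\item $h$ is within $\varepsilon r$ of its tangent map on $I(w,r)$;
\item a neighborhood of $F(w,r)$ lies in $S_t(h)$, and $p\ge(1-\eta)p(w,h(w))$ on it;
\item $\int_{I(w,r)}j\le(1+\eta)j(w)r^{d-1}$.
\end{itemize}
By Vitali's theorem, finitely many disjoint such cubes $I(w_i,r_i)$ carry all but $\eta$ of $\int j$. Put $F_i:=F(w_i,(1-\eta)r_i)$.

Let $(w,z)\in F_i$ and $(w',z')\in F_k$ with $i\ne k$. Then $|w-w'|\ge\eta(r_i+r_k)/2$, and \eqref{Eq:Strict} gives
\[
z'-z\le(1-\theta)\rho(w-w')+\varepsilon(r_i+r_k)<\rho(w-w'),
\]
provided that $\varepsilon$ is a small enough multiple of $\theta\eta$. So the compact sets $F_i$ are pairwise incomparable, and so are small neighborhoods of them. Lemmas~\ref{Lem:Basic} and~\ref{Lem:Flat} now give
\[
\liminf_n\frac{e_n^p(S_t(h))}{a_n}\ge\kappa_d(1-\eta)^d\sum_ij(w_i)r_i^{d-1}
\ge\kappa_d\frac{(1-\eta)^d}{1+\eta}\{J_p(h)-\eta\}.
\]
Let $\eta\downarrow0$.
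\end{proof}

\subsection{Proofs of Theorems~\ref{Thm:Main} and~\ref{Thm:Planar}}

Let $X_1,X_1',X_2,X_2',\ldots$ be i.i.d.\ with regular density $p$, and set $\zeta_n:=\sum_{i\le n}(\delta_{X_i}-\delta_{X_i'})$.

\begin{proposition}\label{Prop:Drift}
For every $f\in L^1(\R^d)$, $\sup_A\{\zeta_n(A)/a_n+\int_Af\}\to M_p(f)$ in $L^1$.
\end{proposition}

\begin{proof}
Replacing the two sample sizes by independent Poisson variables adds or removes $O(\sqrt n)=o(a_n)$ points in expectation. We may thus replace $\zeta_n$ by $\xi$ with intensity $np$.

Next, restrict $p$ and $f$ to $[-k,k]^d$ for a large integer $k$. By Lemmas~\ref{Lem:Basic}(a) and~\ref{Lem:Box},
\[
\E\sup_A|\xi(A\setminus[-k,k]^d)|\le Ca_n\sum_m\Bigl(\sup_{m+[0,1]^d}p\Bigr)^{1-1/d},
\]
where the sum is over the unit cubes not contained in $[-k,k]^d$. A multiple of the same sum bounds the change in $J_p(A)$, uniformly in $A$. The sum and the tail integral of $|f|$ vanish as $k\to\infty$. We may therefore assume that $p$ and $f$ vanish outside a cube and that Lemma~\ref{Lem:Shell} applies.

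Choose a cylinder $\Omega\times[-B,B]$, with $\Omega\subset H$ a cube, that contains these supports in its interior. Every upper set agrees in that interior with one whose profile is bounded by $B$. By the Arzel\`a--Ascoli theorem, these profiles form a compact subset $\mathcal K$ of $C(\Omega)$. Fix $\eta>0$. For $h\in\mathcal K$, Lemma~\ref{Lem:Shell} provides $t=t(h)>0$ such that
\[
\kappa_dJ_p(h)\le\liminf_n\frac{e_n^p(S_t(h))}{a_n}\le\limsup_n\frac{e_n^p(S_t(h))}{a_n}\le\kappa_dJ_p(h)+\eta,
\qquad\int_{S_t(h)}|f|\le\eta .
\]
Let $\mathcal A_h$ be the family of upper sets that lie between $\{z\ge h+t\}$ and $\{z>h-t\}$ above $\Omega$. For every upper set $A$, the set $(A\cap\{z>h-t\})\cup\{z\ge h+t\}$ belongs to $\mathcal A_h$. Hence
\[
\max_{A\in\mathcal A_h}\xi(A)=\xi(\{z\ge h+t\})+G(S_t(h)).
\]
The right side has mean $e_n^p(S_t(h))$ and variance $O(n)=o(a_n^2)$. Thus $\sup_{A\in\mathcal A_h}\{\xi(A)/a_n+\int_Af\}$ is within $2\eta$ of $\kappa_dJ_p(h)+\int_{\{z>h\}}f$, up to an error that vanishes in $L^1$.

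A nearly optimal $h$ gives the lower bound. By compactness, finitely many balls of radius $t(h)$ cover $\mathcal K$, and the corresponding families $\mathcal A_h$ give the upper bound. Let $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Couple each $Y_i$ maximally with $X_i'$, independently of the $X_i$ and of the other pairs. Let $\Pi_n^+$ count the points $X_i'$, and let $\Pi_n^-$ count the points $Y_i$, over the indices with $X_i'\ne Y_i$. Then
\[
V_n=\max_A\{\zeta_n(A)+\Pi_n^+(A)-\Pi_n^-(A)\}.
\]
The mean measure of $\Pi_n^\pm$ has density $n(p-q_n)_\pm$, and the variance of each count is at most its mean. Hence $\Pi_n^\pm(S)/a_n\to\int_Sf_\pm$ in $L^2$ for every Borel set $S$.

The truncation and finite cover in the preceding proof show the following. For each $\eta>0$, there are finitely many pairs $S\subseteq S'$ with $\int_{S'\setminus S}|f|\le\eta$ such that every upper set lies between the sets of some pair. By monotonicity,
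\begin{equation}\label{Eq:ULLN}
\E\sup_A\Bigl|\frac{\Pi_n^\pm(A)}{a_n}-\int_Af_\pm\Bigr|\longrightarrow0 .
\end{equation}
The theorem follows from Proposition~\ref{Prop:Drift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Planar}]
Combine Proposition~\ref{Prop:Square} with the value of $\kappa_2$ in Lemma~\ref{Lem:Flat}, and remove the Poissonization as in Proposition~\ref{Prop:Drift}.
\end{proof}

\subsection{Fluctuations and the normal example}
\label{App:CLT}

\begin{proof}[Proof of Theorem~\ref{Thm:CLT}]
Take $Y_i=X_i'$ and fix $\varepsilon>0$. By well-separation, for a small $\delta>0$ we have
\[
\sup_A\{\kappa_dJ_p(A)+\delta P(A\triangle A^\star)\}\le\kappa_dJ_p^\star+\delta\varepsilon/2 .
\]
Apply Proposition~\ref{Prop:Drift} with $f=\delta p(1-2\cdot\one_{A^\star})$, for which $\int_Af=\delta\{P(A\triangle A^\star)-P(A^\star)\}$. It shows that, uniformly over sets with $P(A\triangle A^\star)>\varepsilon$,
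\[
\zeta_n(A)/a_n\le\kappa_dJ_p^\star-\delta\varepsilon/2+o_P(1).
\]
Since $V_n/a_n\to\kappa_dJ_p^\star$, with probability tending to one we have
\[
V_n-\zeta_n(A^\star)=Z_{n,\varepsilon}:=\sup_{A:\,P(A\triangle A^\star)\le\varepsilon}\{\zeta_n(A)-\zeta_n(A^\star)\},
\]
where $A$ ranges over finite unions of rational orthants.

Let $Z$ be a countable supremum of sums of i.i.d.\ centered variables bounded by one. Then $\Var Z$ is at most $2\E Z$ plus the supremum of the variances of the sums \citep[Ch.~11]{BLM2013}. Therefore
\[
\Var Z_{n,\varepsilon}\le C(\E V_n+n\varepsilon)=Cn\varepsilon+o(n).
\]
Put $D_n:=\{V_n-\zeta_n(A^\star)\}/\sqrt n$. Since $\varepsilon$ is arbitrary, the difference of two independent copies of $D_n$ tends to zero in probability. By bounded differences, this difference has uniformly sub-Gaussian tails, so $\Var D_n\to0$. Hence $(V_n-\E V_n)/\sqrt n=\zeta_n(A^\star)/\sqrt n+o_P(1)$, and the ordinary central limit theorem applies.
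\end{proof}

\begin{proof}[Proof of Example~\ref{Ex:Normal}]
We have $p(w,z)=p_H(w)p_0(z)$, where $p_H$ and $p_0$ are the centered normal densities with covariance $(1-r)I$ on $H$ and variance $1+(d-1)r$ on $\R$. The coordinates of $\dg-\nabla h$ are nonnegative and sum to $\sqrt d$, so their geometric mean is at most $1/\sqrt d$. With $\theta:=1-1/d$,
\[
J_p(h)\le\frac1{\sqrt d}\int_Hp_H(w)^\theta p_0(h(w))^\theta\,dw
\le\frac{p_0(0)^\theta}{\sqrt d}\int_Hp_H^\theta .
\]
Equality holds at $h=0$. Along any maximizing sequence, the second inequality forces $h\to0$ in $p_H$-probability, which gives well-separation. Finally, $\int_Hp_H^\theta=\{2\pi(1-r)\}^{\theta/2}\theta^{-(d-1)/2}$, and \eqref{Eq:Normal} follows.
\end{proof}

\section{Proof of the Finite-Sample Guarantee}

Write $m_n:=\E\overline T$. The key fact is that the randomization distribution depends only weakly on the data. We use the Efron--Stein inequality in the following form \citep[Ch.~3]{BLM2013}. If $F$ is a function of independent variables and $F_i$ does not depend on the $i$th one, then $\Var F\le\sum_i\E(F-F_i)^2$.

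\begin{lemma}\label{Lem:Stable}
For arbitrary $P$ and $Q$, $\Var\overline T\le m_n$. Moreover, if $|\varphi'|\le2/b$ and $\varphi'$ is $(4/b^2)$-Lipschitz, then
\[
\Var\bigl(\E_\sigma\varphi(T(\sigma))\bigr)\le8\Bigl(\frac{m_n}{b^2}+\frac n{b^4}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $T_i(\sigma)$ be the supremum with the $i$th pair omitted. Then $|T(\sigma)-T_i(\sigma)|\le1$. Since $T$ is convex in $\sigma_i$, the average of $T(\sigma)-T_i(\sigma)$ over $\sigma_i$ alone lies in $[0,1]$. Thus $\pi_i:=\E_\sigma\{T(\sigma)-T_i(\sigma)\}\in[0,1]$. Evaluating all the $T_i$ at a common utility shows that $\sum_iT_i(\sigma)\ge(n-1)T(\sigma)$. Hence
\[
\sum_i\pi_i^2\le\sum_i\pi_i\le\overline T,
\]
and the Efron--Stein inequality gives the first claim.

For the second claim, expand $\varphi$ around $T_i(\sigma)$ and average over $\sigma_i$ first. Since $\varphi'(T_i(\sigma))$ does not depend on $\sigma_i$ and the averaged increment is nonnegative,
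\[
\bigl|\E_\sigma\varphi(T(\sigma))-\E_\sigma\varphi(T_i(\sigma))\bigr|\le\frac{2\pi_i}b+\frac2{b^2}.
\]
Apply the Efron--Stein inequality again.
\end{proof}

For any $t\in\R$ and $b>0$, there is a nondecreasing piecewise quadratic function $\varphi_{t,b}$ that satisfies the conditions of the lemma, equals zero on $(-\infty,t-b]$, and equals one on $[t,\infty)$.

\begin{proof}[Proof of Theorem~\ref{Thm:Test}]
By Strassen's theorem, we can construct independent pairs $X_i\le X_i^+$ and $Y_i^-\le Y_i$ with $X_i^+\sim Q$ and $Y_i^-\sim P$. Fix $\sigma$. For each $i$ with $\sigma_i=-1$, replace $u(X_i)-u(Y_i)$ in $T$ by $u(X_i^+)-u(Y_i^-)$. This can only increase the supremum, and the result has the distribution of $T(\sigma)$. Therefore
\begin{equation}\label{Eq:Domination}
\PP(T>t)\le\PP(T(\sigma)>t)\qquad\text{for all }t,
\end{equation}
where the right side averages over the data and the signs.

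Fix a deterministic $b>0$ and set $\varepsilon:=2(m_n/b^2+n/b^4)^{1/3}$. We claim that
\begin{equation}\label{Eq:FixedMargin}
\PP(T>c_\alpha+b)\le\alpha+2\varepsilon .
\end{equation}
We may assume $\alpha+\varepsilon<1$. Choose $t$ with $\PP(T(\sigma)>t)\le\alpha+\varepsilon\le\PP(T(\sigma)\ge t)$. The random variable $\E_\sigma\varphi_{t,b}(T(\sigma))$ has mean at least $\alpha+\varepsilon$ and, by Lemma~\ref{Lem:Stable}, variance at most $\varepsilon^3$. By Chebyshev's inequality, it exceeds $\alpha$ with probability at least $1-\varepsilon$. On that event $\PP_\sigma(T(\sigma)>t-b)>\alpha$, so $c_\alpha>t-b$, and $T>c_\alpha+b$ implies $T>t$. Now \eqref{Eq:Domination} gives \eqref{Eq:FixedMargin}.

Take $b:=K\max\{m_n,\sqrt n\}^{1/2}$. Then $2\varepsilon\le4(2/K^2)^{1/3}\le6K^{-2/3}$. The margin in \eqref{Eq:Test} is at least $b$ unless $m_n>\sqrt n$ and $\overline T<m_n/2$. By Lemma~\ref{Lem:Stable}, that event has probability at most $4/m_n\le4/\sqrt n$.
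\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Power}]
(i) Suppose that $P=Q$ satisfies the hypotheses of Theorem~\ref{Thm:CLT}. Then $T(\sigma)$ has the distribution of $V_n$, so $m_n=\E V_n=O(a_n)$, and the margin in \eqref{Eq:Test} is $o_P(\sqrt n)$. The limiting variance is positive, because $J_p(A^\star)>0$ implies $0<P(A^\star)<1$.

Apply Lemma~\ref{Lem:Stable} to $\varphi_{t,b}$ with $t=m_n+x\sqrt n$ and $b=\eta\sqrt n$, for fixed $x$ and $\eta$. The variance bound tends to zero. Letting $\eta\downarrow0$ shows that the conditional distribution of $\{T(\sigma)-m_n\}/\sqrt n$ converges in probability to the normal law in Theorem~\ref{Thm:CLT}. Hence $(c_\alpha-m_n)/\sqrt n$ converges in probability to its upper $\alpha$-quantile, and the rejection probability tends to $\alpha$. Such $P$ exist by Example~\ref{Ex:Normal}, and Theorem~\ref{Thm:Test} gives the matching uniform upper bound.

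(ii) Use the coupling in the proof of Theorem~\ref{Thm:Main}. The signed measure $\sum_i\sigma_i(\delta_{X_i}-\delta_{X_i'})$ has the distribution of $\zeta_n$. Split each of $\Pi_n^\pm$ according to the sign $\sigma_i$. Both parts satisfy \eqref{Eq:ULLN} with limit $\frac12\int_Af_\pm$, so their contributions to $T(\sigma)/a_n$ cancel asymptotically. Thus $T(\sigma)/a_n\to M_p(0)$ in $L^1$. It follows that the right side of \eqref{Eq:Test}, divided by $a_n$, converges in probability to $M_p(0)$. The left side, divided by $a_n$, converges to $M_p(f)$ by Theorem~\ref{Thm:Main}.
\end{proof}

\end{document}
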